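\documentclass{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\O}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\et}{{\text{\rm \'et}}}
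\newcommand{\ket}{{\text{\rm k\'et}}}
\newcommand{\proet}{{\text{\rm pro\'et}}}
\newcommand{\proket}{{\text{\rm prok\'et}}}
\newcommand{\cts}{\mathrm{cts}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Dol}{Dol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\title{The $p$-adic Simpson correspondence with logarithmic poles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth proper rigid space over a complete algebraically closed extension $K$ of $\Q_p$, with a strict normal crossings divisor $D$. We prove that pro-Kummer-\'etale vector bundles on $(X,D)$ are equivalent to parabolic Higgs bundles with logarithmic poles along $D$, compatibly with tensor products and cohomology. There is no restriction on the dimension, the reduction type, the residues or the size of the Higgs field. The main step is to reduce the Higgs--Tate torsor on a spectral cover to a torsor under a constant sheaf, to which an exponential of $K$ can be applied directly.

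\medskip

In particular, continuous $K$-linear representations of $\pi_1^{\et}(X\setminus D)$ embed fully faithfully into parabolic Higgs bundles. We compute the residues and parabolic weights from the local monodromy, and we determine the essential image in rank one.
\end{abstract}
\maketitle

\section{Introduction}

Over $\C$, non-abelian Hodge theory extends from projective varieties to complements of normal crossings divisors, by work of Simpson \cite{Sim} for curves and of Mochizuki \cite{Moc} in general. The Higgs fields then acquire logarithmic poles and the bundles acquire a parabolic structure. Together these record the monodromy of a local system around the boundary.

In this article we establish the corresponding extension of the $p$-adic Simpson correspondence. Let $K$ be a complete algebraically closed extension of $\Q_p$.

\begin{Theorem}[Proposition~\ref{p:HT}, Theorems~\ref{t:equivalence} and~\ref{t:cohomology}]\label{t:main}
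Let $X$ be a connected smooth proper rigid space over $K$ and let $D\subseteq X$ be a strict normal crossings divisor. Then $(X,D)$ admits a Higgs--Tate torsor. Such a torsor, together with an exponential $\Exp$ of $K$, determines an exact tensor equivalence
\[
S:\Big\{\begin{array}{c}\text{parabolic Higgs bundles $(E,\theta)$}\\ \text{on $(X,D)$}\end{array}\Big\}
\xrightarrow{\ \sim\ }
\Big\{\begin{array}{c}\text{pro-Kummer-\'etale}\\ \text{vector bundles on $(X,D)$}\end{array}\Big\}
\]
and natural isomorphisms
\[
R\Gamma\big(X_\proket,S(E,\theta)\big)\cong R\Gamma\big(X_\ket,(E\otimes\Omega_X^\bullet(\log D),\theta)\big).
\]
\end{Theorem}

Here we use the Kummer \'etale and pro-Kummer-\'etale sites of Diao--Lan--Liu--Zhu \cite{DLLZ}. A \emph{parabolic Higgs bundle} is a vector bundle $E$ on $X_\ket$ with a linear map $\theta:E\to E\otimes\Omega^1_X(\log D)$ such that $\theta\wedge\theta=0$. Locally, $E$ is an equivariant bundle on a cover obtained by taking roots of the equations of $D$. This can be translated into filtrations with rational weights, cf.\ \cite{BV}. A \emph{pro-Kummer-\'etale vector bundle} is a finite locally free module over the completed structure sheaf $\wh\O$ of $X_\proket$. A Higgs--Tate torsor (Definition~\ref{d:HT}) plays the role of the $B_{\mathrm{dR}}^+/\xi^2$-lift which one has to choose already when $D=\emptyset$.

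\subsection{Local systems on open varieties}
Let $U=X\setminus D$. By Nagata and Hironaka, $U$ can be any connected smooth algebraic variety over $K$. Continuous representations of $\pi_1^\et(U)$ form a full subcategory of the target of $S$, and Theorem~\ref{t:main} has the following consequence.

Let $y\in X(K)$ lie on exactly one component of $D$, and let $t$ be the generator of the inertia group $\wh\Z(1)$ at $y$ given by a choice of roots of unity. Then $t$ acts on the fibre $E_y$ by an automorphism $t_E$ of finite order, whose eigenvalues encode the parabolic weights. For an endomorphism $A=A_s+A_n$ in Jordan decomposition, we put $\Exp(A)=\Exp(A_s)\exp(A_n)$, where $\Exp$ is applied to the eigenvalues of $A_s$.

\begin{Theorem}\label{t:reps}
The inverse of $S$ induces a fully faithful exact tensor functor $\rho\mapsto(E,\theta)$ from continuous finite dimensional $K$-linear representations of $\pi_1^\et(U)$ to parabolic Higgs bundles on $(X,D)$. It has the following properties:
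\begin{enumerate}
\item The local monodromy $\rho(t)$ is conjugate to $t_E\cdot\Exp(\Res_y\theta)$.
\item If $\rho$ comes from a $\Z_p$-local system $\mathbb L$ on $U$, then
\[H^q_\et(U,\mathbb L)\otimes_{\Z_p}K\cong H^q\big(X_\ket,(E\otimes\Omega_X^\bullet(\log D),\theta)\big).\]
\end{enumerate}
\end{Theorem}

Part (1) is the $p$-adic form of Simpson's table of weights and eigenvalues \cite{Sim}: An eigenvalue $a$ of $\rho(t)$ gives the eigenvalue $\log a$ of the residue, with parabolic weight given by the root of unity $a/\Exp(\log a)$.

In rank one we can say which Higgs bundles occur. Every line bundle $L$ on $X_\ket$ has a power $L^N$ which comes from $X$, and we set $c_1(L)=c_1(L^N)/N$. We call $L$ \emph{topologically torsion} if some such power is topologically torsion in the sense of Heuer \cite{Heu24}. These $L$ form a subgroup $\Pic(X_\ket)^{\mathrm{tt}}$.

\begin{Theorem}\label{t:rank-one}
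The functor of Theorem~\ref{t:reps} induces an isomorphism of groups
\[\Hom_\cts(\pi_1^\et(U),K^\times)\cong\Pic(X_\ket)^{\mathrm{tt}}\times H^0(X,\Omega^1_X(\log D)).\]
Triangularisable representations correspond exactly to successive extensions of these Higgs line bundles. If $X$ is projective and $K=\C_p$, then $L$ is topologically torsion if and only if $c_1(L)=0$ in $\mathrm{NS}(X)\otimes\Q$.
\end{Theorem}

\begin{Remark}
When $\pi_1^\et(U)$ is abelian, for instance when $U$ is a semi-abelian variety, this describes the essential image in every rank. We do not determine it for general representations.
\end{Remark}

\subsection{The logarithmic correspondence: known results}
Logarithmic poles have been part of the $p$-adic theory since Faltings' article \cite{Fal}. For varieties with toroidal models over $p$-adic fields, he constructed a correspondence between \emph{small} generalised representations and \emph{small} Higgs bundles, and he removed the smallness condition for curves. The small theory was developed systematically by Abbes--Gros and Tsuji \cite{AGT}. Diao--Lan--Liu--Zhu \cite{DLLZ2} attach logarithmic Higgs bundles to local systems defined over a $p$-adic field, in which case the Higgs field is nilpotent. Rodr\'iguez Camargo \cite{RC} constructs a canonical Higgs field on a pro-Kummer-\'etale vector bundle itself.

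For $D=\emptyset$, the equivalence in Theorem~\ref{t:main} is due to Heuer \cite{Heu25}, after the case of line bundles in \cite{Heu22,Heu24}. Bhatt and Zhang have reinterpreted it in terms of a gerbe on the cotangent bundle, see \cite{Bha}. These results leave the following question.

\begin{Question}\label{q}
For $D\neq\emptyset$ and $\dim X\geq2$, are pro-Kummer-\'etale vector bundles equivalent to logarithmic Higgs bundles, with no smallness assumption?
\end{Question}

Shao \cite{Sha} has recently discussed the extension of the correspondence to open varieties. He notes that the local theory of small objects carries over, and expects a positive answer. Theorem~\ref{t:main} confirms this, the Higgs bundles being taken on the Kummer \'etale site. One cannot reduce to $D=\emptyset$ by passing to a finite cover, as this does not kill a non-zero residue.

\subsection{An approach via torsors under constant sheaves}
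As in \cite{Fal} and \cite{Heu25}, we obtain $S(E,\theta)$ by twisting $E$ along its spectral cover $Z\to X$, and the twist is an exponential of the Higgs--Tate torsor. Heuer constructs this exponential inside a rigid analytic moduli space of rigidified line bundles. We give a different construction, which needs neither a moduli space nor a base point.

We give $Z$ the log structure pulled back from $X$. Although $Z$ may be singular and non-reduced, we deduce from Scholze's primitive comparison theorem that
\[R\Gamma(Z_\ket,K/p^2\m)\xrightarrow{\ \sim\ }R\Gamma(Z_\ket,\O/p^2\m\O^+).\]
Thus every additive torsor on $Z$ has, modulo $p^2\m\O^+$, a unique reduction to a constant sheaf. To the constant sheaf we apply $\Exp$, and on $p^2\m\O^+$ the exponential series converges. The uniqueness of the reduction gives functoriality and the compatibility with tensor products.

It remains to know that a logarithmic Higgs--Tate torsor exists. We deduce this from the case without boundary, applied to an auxiliary smooth proper space whose fibres over $X$ degenerate along $D$.

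\subsection*{Structure of the article}
Section 2 contains the local correspondence. In section 3 we construct Higgs--Tate torsors, and in section 4 we exponentiate them and prove the equivalence. Cohomology is compared in section 5. In section 6 we turn to representations and prove Theorems~\ref{t:reps} and~\ref{t:rank-one}.

\subsection*{Notation}
We write $\m\subseteq\O_K$ for the maximal ideal. We fix a compatible system of primitive roots of unity in $K$ and omit all Tate twists. An \emph{exponential} is a homomorphism $\Exp:K\to1+\m$ which is given by the exponential series on $p^2\O_K$. It exists because $1+\m$ is divisible, and it satisfies $\log\circ\Exp=\mathrm{id}$. Almost mathematics is with respect to $\m$.

Throughout, $(X,D)$ is as in Theorem~\ref{t:main}, $d=\dim X$, and $D_1,\dots,D_r$ are the smooth components of $D$. We put $\Omega^q=\Omega^q_X(\log D)$, $\Omega=\Omega^1$ and $T=\Omega^\vee$. From now on ``Higgs bundle'' means parabolic Higgs bundle, and we often regard $\theta$ as an action of $\Sym T$. Let $\nu:X_\proket\to X_\ket$ be the projection. We omit $\nu^{-1}$ from the notation, and for an $\O$-module $E$ on $X_\ket$ we write $\wh E=E\otimes_\O\wh\O$.

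\section{The local correspondence}
The results of this section are the logarithmic version of Faltings' local correspondence \cite{Fal}, see also \cite{AGT,RC,Sha}. We include proofs in the form that we need.

\subsection{Charts}
\begin{Definition}
A \textbf{chart} is an affinoid $V=\Spa(R)$ in $X_\ket$ with a map to the polydisc $\Spa K\langle z_1,\dots,z_d\rangle$ which is a composition of rational localisations and finite \'etale maps, such that the log structure of $V$ is defined by $z_1\cdots z_d$. Some of the $z_i$ may be units. Let $V_m\to V$ be the cover obtained by adjoining all $z_i^{1/m}$.

A \textbf{refinement} of $V$ is a composition $V'\to V_m$ of rational localisations and finite \'etale maps, regarded as a chart with coordinates $z_i^{1/m}$.
\end{Definition}

The tower $V_\infty=\varprojlim V_m\to V$ is a torsor under $\Gamma=\wh\Z^d$, with standard generators $\gamma_i$. Let $c_i:\Gamma\to\Z_p$ be the projections and let $\partial_i=z_i\,\partial/\partial z_i\in T(V)$. The homomorphism
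\[c:=\textstyle\sum_i c_i\partial_i:\Gamma\to T(V)\]
is compatible with refinements, which replace $\gamma_i$ by $m\gamma_i$ and $\partial_i$ by $m\partial_i$. We use the following foundational results.

\begin{Proposition}[Diao--Lan--Liu--Zhu]\label{p:facts}
Let $V=\Spa(R)$ be a chart.
\begin{enumerate}
\item Every object of $X_\ket$ is covered by charts. Every Kummer \'etale cover of $V$ is dominated by a cover by refinements of $V$.
\item A finite $R$-module $M$ defines a sheaf on $V_\ket$ with global sections $M$ and no higher cohomology.
\item For an abelian sheaf $F$ on $X_\ket$ we have $R\nu_*F=F$, and $H^q(\varprojlim W_j,F)=\varinjlim H^q(W_j,F)$ on qcqs objects of $X_\proket$. Moreover, $\wh\O/p^k\wh\O^+=\O/p^k\O^+$.
\item $V_\infty$ is log affinoid perfectoid, and $R_\infty:=\wh\O(V_\infty)$ is the completed direct sum of the $Rz^a$ for $a\in(\Q\cap[0,1))^d$. Vector bundles on a log affinoid perfectoid object are equivalent to finite projective modules and have no higher cohomology.
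\end{enumerate}
\end{Proposition}

See \cite[Lemma 4.2.5, \S4.3, Propositions 5.1.6 and 5.1.7, \S5.4, \S6.1]{DLLZ}. By (4), vector bundles $\cV$ on $V_\proket$ are finite projective $R_\infty$-modules with a continuous semilinear $\Gamma$-action, and $R\Gamma(V,\cV)=R\Gamma_\cts(\Gamma,\cV(V_\infty))$.

\subsection{Small Higgs bundles}
\begin{Definition}
A Higgs bundle $(E,\theta)$ on a chart $V$ is \textbf{small} if $E$ has a basis in which the $\theta_i:=\theta(\partial_i)$ have entries in $p^3R^\circ$. We then let $\LS_V(E,\theta)$ be the vector bundle given by $E(V)\otimes_RR_\infty$, with $\gamma$ acting as $\exp(\theta(c(\gamma)))\otimes\gamma$.
\end{Definition}

Smallness and $\LS$ are compatible with refinements. Every Higgs bundle on $V$ becomes small on a cover by refinements: First make $E$ free, then take $m$ divisible by a large power of $p$.

\begin{Lemma}\label{l:Koszul}
Let $M$ be a finite $R$-module with commuting endomorphisms $\theta_1,\dots,\theta_d$. Assume that $\theta_iM_0\subseteq p^3M_0$ for a finite $R^\circ$-submodule $M_0$ which generates $M$. Let $\Gamma$ act on $M$ by $\exp(\sum c_i\theta_i)$. Then, naturally in $M$,
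\[R\Gamma_\cts(\Gamma,M\otimes_RR_\infty)=R\Gamma_\cts(\Gamma,M)\cong\Kos(\theta_1,\dots,\theta_d;M).\]
\end{Lemma}
\begin{proof}
Write $M\otimes_RR_\infty=M\oplus M_1\oplus\dots\oplus M_d$, where $M_i$ is the completed sum of those $Mz^a$ for which $a_i$ is the first non-zero entry of $a$. On such a summand, $\gamma_i-1=\zeta\exp(\theta_i)-1$ for a root of unity $\zeta\neq1$. As $\zeta-1$ divides $p$, this is $\zeta-1$ times an automorphism of $M_0z^a$. So $\gamma_i-1$ has a bounded inverse on $M_i$, and $M_i$ has no cohomology.

The prime-to-$p$ part of $\Gamma$ acts trivially on $M$. Hence the cohomology of $M$ is computed by the Koszul complex of the $\exp(\theta_i)-1$, and $\exp(\theta_i)-1$ is $\theta_i$ times an invertible power series in $\theta_i$.
\end{proof}

\begin{Proposition}\label{p:local}
Let $V$ be a chart.
\begin{enumerate}
\item The functor $\LS_V$ is fully faithful.
\item For any vector bundle $\cV$ on $V_\proket$, there is a cover of $V$ by refinements $V'$ such that $\cV|_{V'}$ is in the essential image of $\LS_{V'}$.
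\end{enumerate}
\end{Proposition}
\begin{proof}
Part (1) is Lemma~\ref{l:Koszul} in degree $0$, applied to the internal Hom.

For (2), note that rational subsets of $V_\infty$ come from a finite level. So we may assume that $\cV(V_\infty)$ is free, and that the action is given by a continuous cocycle $u:\Gamma\to\GL_n(R_\infty)$. Let $A\subseteq R_\infty$ be the completed sum of the $R^\circ z^a$. This is an open bounded subring. Write $A=A_m\oplus N_m$, where $A_m$ is the sum of the terms with $ma\in\Z^d$ and $N_m$ is the completed sum of the others. On each summand of $N_m$ some element of $m\Gamma$ acts by a root of unity $\neq1$, so $p$ kills $H^1_\cts(m\Gamma,N_m/p^3)$.

Choose $m$ with $u(m\Gamma)\subseteq1+p^3M_n(A)$, and restrict to $m\Gamma$. Suppose that for some $k\geq3$,
\[u_\gamma=w_\gamma+p^ky_\gamma,\qquad w_\gamma\in1+p^3M_n(A_m),\quad y_\gamma\in M_n(N_m).\]
This holds for $k=3$. The $N_m$-component of the cocycle relation shows that $y$ is an additive cocycle modulo $p^3$. Hence $py_\gamma\equiv(\gamma-1)h\bmod p^3$ for some $h\in M_n(N_m)$. With $g=1-p^{k-1}h$ we find
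\[g^{-1}u_\gamma\gamma(g)\equiv u_\gamma-p^{k-1}(\gamma-1)h\equiv w_\gamma\mod p^{k+1}.\]
So we can replace $k$ by $k+1$. In the limit we obtain a basis in which $u$ is a continuous homomorphism $m\Gamma\to1+p^3M_n(A_m)$. The logarithms of the images of the generators define a small Higgs field on $V_m$ which gives rise to $\cV|_{V_m}$.
\end{proof}

\begin{Corollary}\label{c:HT}
There is an isomorphism of graded algebras $\bigoplus_q\Omega^q\cong\bigoplus_qR^q\nu_*\wh\O$ which on any chart sends $\dlog z_i$ to the class of $c_i$. It is functorial for morphisms $(X',D')\to(X,D)$ that send $X'\setminus D'$ into $U$.
\end{Corollary}
\begin{proof}
By Lemma~\ref{l:Koszul}, $H^*(V,\wh\O)$ is the exterior algebra over $R$ on the $c_i$, and $c_i$ is the Kummer class of $z_i$. Over $U$, the resulting isomorphism is the canonical one of \cite[Proposition 3.23, Lemma 3.24]{Sch}. Independence of the chart and functoriality are identities between maps of vector bundles, so they can be checked away from the boundary.
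\end{proof}

\section{Logarithmic Higgs--Tate torsors}
The torsor of liftings of Faltings and Abbes--Gros \cite{Fal,AGT} enters our construction through only one property, which we take as a definition.

\begin{Definition}\label{d:HT}
A \textbf{Higgs--Tate torsor} is a $\wh T$-torsor $\cT$ on $X_\proket$ whose class in $H^0(X_\ket,R^1\nu_*\wh T)=\End(T)$ is the identity.
\end{Definition}

Explicitly, this says that for any chart $V$ there is a section $\sigma\in\cT(V_\infty)$ with
\begin{equation}\label{eq:sigma}
\gamma\sigma=\sigma+c(\gamma)\quad\text{for all }\gamma\in\Gamma.
\end{equation}

\begin{Proposition}\label{p:HT}
The pair $(X,D)$ admits a Higgs--Tate torsor.
\end{Proposition}
\begin{proof}
By the Leray sequence of $\nu$, we need to see that the class
\[o(X,D):=d_2(\mathrm{id})\in H^2(X_\ket,T)=H^2(X,T)\]
vanishes. This is known if $D=\emptyset$: A smooth proper rigid space lifts to $B_{\mathrm{dR}}^+/\xi^2$, and a lift splits $\tau_{\leq1}R\nu_*\wh\O$, see \cite[\S7]{Guo} and \cite[\S2]{Heu25}. By Corollary~\ref{c:HT} and functoriality of the Leray sequence, any morphism of pairs $f:(X',D')\to(X,D)$ satisfies
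\begin{equation}\label{eq:o}
(df)_*\,o(X',D')=f^*o(X,D)\quad\text{in }H^2(X',f^*T).
\end{equation}

Let $Y_i$ be the blow-up of $X\times\mathbb P^1$ along $D_i\times\{0\}$, and consider
\[q:Y:=Y_1\times_X\dots\times_XY_r\to X.\]
The map $Y_i\to X$ is flat. Its fibres are projective lines outside $D_i$, and pairs of lines meeting in a node over $D_i$. Near the nodes it is given by $z_i=t_iu_i$, where $z_i$ is an equation of $D_i$. Since $D$ has normal crossings, $Y$ is smooth and proper, and $q^{-1}D$ is a strict normal crossings divisor. By cohomology and base change, $Rq_*\O_Y=\O_X$, and this persists after any base change. The same applies to the product of any subset of the $Y_i$.

Let $\Theta_X$ and $\Theta_Y$ be the ordinary tangent bundles and $N_i$ the normal bundle of $D_i$, so that $\Theta_X/T=\bigoplus N_i$. Let $\Sigma_i\subseteq Y$ be the preimage of the locus of nodes in $Y_i$. Locally $\Sigma_i$ is defined by $t_i=u_i=0$. The equations $z_i=t_iu_i$ show that the image of $\Theta_Y\to q^*\Theta_X$ is
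\[G:=\ker\big(q^*\Theta_X\to\textstyle\bigoplus_iq^*N_i|_{\Sigma_i}\big).\]
We therefore have an exact sequence
\[0\to q^*T\to G\to\textstyle\bigoplus_i\ker\big(q^*N_i\to q^*N_i|_{\Sigma_i}\big)\to0.\]
The locus of nodes in $Y_i$ maps isomorphically to $D_i$, so $\Sigma_i\to D_i$ is a base change of the product of the $Y_j$ with $j\neq i$. Hence both $q^*N_i$ and $q^*N_i|_{\Sigma_i}$ have derived direct image $N_i$. It follows that the last term of the sequence has no cohomology, and that
\begin{equation}\label{eq:G}
H^2(X,T)=H^2(Y,q^*T)\xrightarrow{\ \sim\ }H^2(Y,G).
\end{equation}

The map from the logarithmic tangent bundle of $(Y,q^{-1}D)$ to $G$ factors both through $q^*T$ and through $\Theta_Y$. We apply \eqref{eq:o} to the morphisms from $(Y,q^{-1}D)$ to $(X,D)$ and to $(Y,\emptyset)$. This shows that $o(X,D)$ and $o(Y,\emptyset)$ have the same image in $H^2(Y,G)$. The second class is zero, hence so is the first by \eqref{eq:G}.
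\end{proof}

\section{Exponentiating the Higgs--Tate torsor}
From now on we fix a Higgs--Tate torsor $\cT$ and an exponential $\Exp$. This section is devoted to the proof of the following result.

\begin{Theorem}\label{t:equivalence}
These choices determine an exact tensor equivalence $S$ from Higgs bundles on $X_\ket$ to vector bundles on $X_\proket$. Its inverse is exact, and $S(E,0)=\wh E$.
\end{Theorem}

We first set up a twisting procedure which depends on an auxiliary torsor. Properness is then used to single out such a torsor on $X$.

\subsection{Twisting along a spectral cover}\label{s:twist}
In this subsection $Y$ is $X$, a chart, or a $K$-point of $X$ with the induced log structure. We also write $T$ and $\cT$ for their pullbacks to $Y$.

\begin{Definition}
A \textbf{spectral algebra} on $Y$ is a coherent commutative $\O_Y$-algebra $B$ with a linear map $\tau:T\to B$. A \textbf{$B$-bundle} is a vector bundle on $Y_\ket$ with a $B$-module structure extending its $\O$-module structure. Via $\tau$, it is a Higgs bundle.
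\end{Definition}

Let $g:Z\to Y$ be the finite morphism defined by $B$, where $Z$ carries the pulled back log structure. As $g$ is strict, the sheaf $B$ on $Y_\ket$ is $g_*\O_Z$. Let $B^{\circ\circ}=g_*(\m\O_Z^+)$ be the subsheaf of topologically nilpotent sections. Then $1+B^{\circ\circ}$ is the sheaf of topologically $p$-torsion units in the sense of \cite{Heu24}. The logarithm identifies $1+p^2B^{\circ\circ}$ with $p^2B^{\circ\circ}$, and we put
\[\ol B:=B/p^2B^{\circ\circ},\qquad \ol G_B:=(1+B^{\circ\circ})/(1+p^2B^{\circ\circ}).\]

\begin{Lemma}\label{l:log}
The functor $g_*$ is exact on abelian Kummer \'etale sheaves, and the sequence
\[0\to g_*\mu_{p^\infty}\to\ol G_B\xrightarrow{\log}\ol B\to0\]
on $Y_\ket$ is exact.
\end{Lemma}
\begin{proof}
Exactness of $g_*$ is clear if $Y$ is a point. Otherwise, consider a torsor on $(Z\times_YV)_\ket$ for a chart $V$. By \cite[Lemma 4.2.5]{DLLZ}, a quasi-compact trivialising cover becomes \'etale over some $Z\times_YV_m$. Finite morphisms have no higher \'etale direct images \cite[Proposition 2.6.3]{Hub}, so the torsor is trivial locally on $V_m$. Thus $R^1g_*=0$.

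It now suffices to treat the analogous sequence on $Z_\ket$. For a local section $b$ of $\O_Z$ and $k\gg0$, any $p^k$-th root of $\exp(p^kb)$ lies in $1+\m\O_Z^+$ and has logarithm $b$. If $w\in1+\m\O_Z^+$ has logarithm $0$, then locally some $w^{p^k}$ lies in $1+p^2\m\O_Z^+$, hence equals $1$. This proves exactness before passing to the quotients, and therefore also after.
\end{proof}

Locally on $Y$, choose a basis of $T$ whose image under $\tau$ lies in $p^2B^{\circ\circ}$. Let $\Lambda\subseteq T$ and $\wh\Lambda\subseteq\wh T$ be its spans over $\O^+$ and $\wh\O^+$. We get a homomorphism
\[\ol\tau:\wh T\to\wh T/\wh\Lambda=T/\Lambda\to\ol B\]
of sheaves on $Y_\proket$. It is unchanged when $\Lambda$ is made smaller, so it is globally defined. By Proposition~\ref{p:facts}(3), the pushout $\ol\tau_*\cT$ is a $\ol B$-torsor on $Y_\ket$.

\begin{Definition}
A \textbf{multiplicative lift} for $(B,\tau)$ is a $\ol G_B$-torsor $\cP$ on $Y_\ket$ with a map $\cP\to\ol\tau_*\cT$ which is equivariant for $\log$. Given one, we define
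\[\cA:=\wh T\times_{\ol B}\ol G_B,\qquad\cF:=\cT\times_{\ol\tau_*\cT}\cP.\]
By Lemma~\ref{l:log}, $\cF$ is a torsor under the abelian sheaf $\cA$ on $Y_\proket$.
\end{Definition}

\begin{Lemma}\label{l:action}
For any $B$-bundle $E$ there is a unique $\wh\O$-linear action $\mathbf e$ of $\cA$ on $\wh E$ such that:
\begin{enumerate}
\item If $v\in T$ and $w\in1+B^{\circ\circ}$ satisfy $\log w=\tau(v)$, then $\mathbf e(v,\ol w)$ is multiplication by $w$.
\item Locally, for all sufficiently small $\Lambda$, we have $\mathbf e(u,1)=\exp(\theta(u))$ for $u\in\wh\Lambda$.
\end{enumerate}
This action commutes with $B$-linear maps.
\end{Lemma}
\begin{proof}
We may work locally, choose a basis of $E$, and take $\Lambda$ so small that $\theta(\Lambda)\subseteq p^2M_n(\O^+)$. Let $\cA_0$ be the sheaf of pairs $(v,w)$ as in (1). We claim that
\[\cA_0\times\wh\Lambda\to\cA,\qquad((v,w),u)\mapsto(v+u,\ol w)\]
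is surjective. Indeed, any section of $\cA$ is locally of the form $(v+u,\ol w)$ with $v\in T$, $u\in\wh\Lambda$ and $w\in1+B^{\circ\circ}$. Then $\tau(v)-\log w\in p^2B^{\circ\circ}$, and multiplying $w$ by the exponential of this difference achieves $(v,w)\in\cA_0$.

A section of the kernel has $u=-v$, so $v\in\Lambda$. It also has $w\in1+p^2B^{\circ\circ}$, so $w=\exp(\tau(v))$. The homomorphism $((v,w),u)\mapsto w\exp(\theta(u))$ is therefore trivial on the kernel and defines $\mathbf e$. Surjectivity for arbitrarily small $\Lambda$ gives uniqueness, so the local actions glue. It also gives the last assertion.
\end{proof}

We can thus form the vector bundle
\[S_\cP(E):=\cF\times^{\cA}\wh E\]
on $Y_\proket$. The same definition applies to $B$-bundles on any object of $Y_\ket$. Properties (1) and (2) show that the construction commutes with pullback in $Y$, and with change of the spectral algebra, provided that $\cP$ is pushed out accordingly.

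\begin{Lemma}\label{l:local-form}
Let $Y$ be $X$ or a chart. Let $V\in Y_\ket$ be a chart, with arbitrary coordinates, and suppose that finitely many $B$-bundles $E_j$ on $V$ are given. Then $V$ is covered by refinements $V'$ on which the $E_j$ are small and on which there are isomorphisms $S_\cP(E_j)\cong\LS_{V'}(E_j)$, compatible with all $B$-linear maps between the $E_j$.
\end{Lemma}
\begin{proof}
We may assume that the $E_j$ are free. Choose $\Lambda$ as in Lemma~\ref{l:action}(2) for all $E_j$, and $\sigma$ as in \eqref{eq:sigma}. The image of $\sigma$ in $(\ol\tau_*\cT)(V_\infty)$ comes from some $V_m$, and it lifts to a section $s$ of $\cP$ on the members of a cover by refinements. Refining further, we can arrange that the $E_j$ are small and that $\partial_i\in\Lambda$.

Then $f=(\sigma,s)\in\cF(V'_\infty)$ satisfies $\gamma f=f\cdot(c(\gamma),1)$, because $s$ is defined over $V'$. So $f$ identifies $S_\cP(E_j)(V'_\infty)$ with $\wh E_j(V'_\infty)$ in such a way that $\gamma$ acts as $\mathbf e(c(\gamma),1)\circ\gamma=\exp(\theta(c(\gamma)))\otimes\gamma$.
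\end{proof}

\subsection{Reduction to a constant sheaf}
Now let $Y=X$. We put $C_B:=g_*(K/p^2\m)$, the direct image of a constant sheaf on $Z_\ket$.

\begin{Proposition}\label{p:constant}
For any spectral algebra $B$ on $X$, the natural map
\[R\Gamma(X_\ket,C_B)\to R\Gamma(X_\ket,\ol B)\]
is an isomorphism. In particular, pushout is an equivalence from $C_B$-torsors to $\ol B$-torsors.
\end{Proposition}
\begin{proof}
We first show that
\begin{equation}\label{eq:primitive}
R\Gamma(Z_\ket,\O_K/p)\to R\Gamma(Z_\ket,\O^+/p)
\end{equation}
is an almost isomorphism. Let $\varepsilon:Z_\ket\to Z_\et$ be the projection, and let $z$ be a geometric point of $Z$ whose image lies on exactly $k$ of the $D_i$. A cofinal system of Kummer \'etale neighbourhoods of $z$ is obtained from the \'etale neighbourhoods by adjoining roots of the $k$ local equations. Hence for any abelian sheaf $F$,
\begin{equation}\label{eq:stalk}
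(R^q\varepsilon_*F)_z=H^q(\wh\Z^k,F_{\wt z}),
\end{equation}
where $\wt z$ is a log geometric point over $z$, cf.\ \cite[\S4.4]{DLLZ}.

The stalk of $\O^+/p$ at $z$ or at $\wt z$ is the reduction modulo $p$ of the valuation ring of the residue field, because a function which vanishes at a point is locally in $p\O^+$. The two residue fields agree. So $\O^+/p$ has the same stalk at $\wt z$ as at $z$, with trivial action of $\wh\Z^k$. For the same reason, its \'etale stalks are unchanged by passage to a closed subspace.

For $J\subseteq\{1,\dots,r\}$, let $\iota_J:Z_J\to Z$ be the preimage of $\bigcap_{i\in J}D_i$. By \eqref{eq:stalk}, cup products of the Kummer classes of the local equations give compatible isomorphisms
\[R^q\varepsilon_*(\O_K/p)=\bigoplus_{|J|=q}\iota_{J*}(\O_K/p),\qquad R^q\varepsilon_*(\O^+/p)=\bigoplus_{|J|=q}\iota_{J*}(\O_{Z_J}^+/p).\]
The primitive comparison theorem \cite[Theorem 3.17]{Sch} says that for any proper rigid space $W$ over $K$, not necessarily smooth, the map $H^*_\et(W,\F_p)\otimes\O_K/p\to H^*_\et(W,\O^+/p)$ is an almost isomorphism. We apply it to the $Z_J$. The Leray spectral sequence of $\varepsilon$ then shows that \eqref{eq:primitive} is an almost isomorphism.

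By d\'evissage and passage to the colimit, the same holds for $K/p^2\O_K\to\O/p^2\O^+$. We now apply $\m\otimes_{\O_K}-$. This functor is exact and kills almost zero modules. It commutes with cohomology on $Z_\ket$, since $Z$ is qcqs and $\m$ is a filtered union of free modules of rank one. Thus $K/p^2\m\to\O/p^2\m\O^+$ induces an actual isomorphism on cohomology. We conclude by exactness of $g_*$.
\end{proof}

Consequently, there is a $C_B$-torsor $\cQ_B$ with an equivariant map $\cQ_B\to\ol\tau_*\cT$, and this pair is unique up to unique isomorphism. The exponential induces a homomorphism $\Exp:C_B\to\ol G_B$ whose composition with $\log$ is the natural map. Therefore
\[\cP_B:=\Exp_*\cQ_B\]
is a multiplicative lift. We write $S_B:=S_{\cP_B}$. The uniqueness of $\cQ_B$ implies:

\begin{Corollary}\label{c:functorial}
The formation of $\cP_B$ commutes with pushout along morphisms of spectral algebras, and it is additive in $\tau$. If $\ol\tau=0$, then $\cP_B$ has a canonical section over the zero section of $\ol\tau_*\cT=\ol B$. These identifications are compatible with each other.
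\end{Corollary}

\subsection{The global correspondence}
Any tuple $b\in\bigoplus_{i=1}^nH^0(X,\Sym^i\Omega)$ defines a spectral algebra $B_b$, namely the quotient of $\Sym T$ by the relations
\[v^n+b_1(v)v^{n-1}+\dots+b_n(v)=0\qquad(v\in T).\]
In a local basis, the left hand side is a polynomial in the coordinates of $v$, and the ideal is generated by its finitely many coefficients. Each basis vector satisfies a monic equation, so $B_b$ is coherent. By Cayley--Hamilton, a Higgs bundle with characteristic polynomial $b$ is a $B_b$-bundle.

\begin{proof}[Proof of Theorem~\ref{t:equivalence}]
The coherent quotients $B$ of $\Sym T$ form a cofiltered system, since $B_1$ and $B_2$ are dominated by the image of $\Sym T$ in $B_1\times B_2$. Every Higgs bundle is a $B$-bundle for one of them. By Corollary~\ref{c:functorial}, $S(E,\theta):=S_B(E)$ is canonically independent of $B$, and so defines a functor. It can also be computed using any other spectral algebra acting on $E$ which induces $\theta$. Taking $B=\O$ and $\tau=0$ gives $S(E,0)=\wh E$.

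\emph{Exactness.} Locally on $X_\proket$, the functor $S_B$ is $E\mapsto\wh E$. This preserves short exact sequences of vector bundles. It also reflects them, as one sees on the fibres at $K$-points of charts.

\emph{Tensor products.} Let $E_i$ be a bundle over $(B_i,\tau_i)$ for $i=1,2$. Then $E_1\otimes E_2$ is a bundle over $B=B_1\otimes B_2$, with $\tau=\tau_1\otimes1+1\otimes\tau_2$. Corollary~\ref{c:functorial} gives a map $\cF_1\times_\cT\cF_2\to\cF$ which is equivariant for
\[\cA_1\times_{\wh T}\cA_2\to\cA,\qquad(u,\ol w_1,\ol w_2)\mapsto(u,\ol w_1\otimes\ol w_2).\]
Under this homomorphism $\mathbf e=\mathbf e_1\otimes\mathbf e_2$, as one checks on the two kinds of generators in Lemma~\ref{l:action}. We obtain $S(E_1)\otimes S(E_2)\cong S(E_1\otimes E_2)$. This respects the associativity, symmetry and unit constraints by uniqueness of the torsors $\cQ_B$.

\emph{Full faithfulness.} Let $B$ be a coherent quotient of $\Sym T$, and let $E,E'$ be $B$-bundles on an object of $X_\ket$. Morphisms of Higgs bundles between them are the same as $B$-linear maps. By Lemma~\ref{l:local-form} and Proposition~\ref{p:local}(1), the map of sheaves
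\[\mathcal Hom_B(E,E')\to\nu_*\mathcal Hom(S_B(E),S_B(E'))\]
is bijective on a family of charts which cover every object. So it is an isomorphism. In other words, $S_B$ is a fully faithful morphism of stacks on $X_\ket$.

\emph{Essential surjectivity.} Let $\cV$ be a vector bundle on $X_\proket$. By Proposition~\ref{p:local}(2), there is a cover by charts $V_\alpha$ with $\cV|_{V_\alpha}\cong\LS_{V_\alpha}(E_\alpha,\theta_\alpha)$. We claim that the $(E_\alpha,\theta_\alpha)$ are locally isomorphic on the overlaps.

Let $B_\alpha$ be the image of $\Sym T$ in $\mathcal End(E_\alpha)$, a spectral algebra on $V_\alpha$. After refining the cover, $\ol\tau_*\cT$ is trivial on $V_\alpha$, so there is a multiplicative lift $\cP_\alpha$. By Lemma~\ref{l:local-form} for the chart $V_\alpha$, the bundle $S_{\cP_\alpha}(E_\alpha)$ is locally isomorphic to $\cV$ in the Kummer \'etale topology. Now let $V$ be any chart mapping to $V_\alpha\times_XV_\beta$. Applying the same lemma to $V$, we find a cover by refinements $V'$ of $V$ on which
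\[\LS_{V'}(E_\alpha,\theta_\alpha)\cong\cV|_{V'}\cong\LS_{V'}(E_\beta,\theta_\beta).\]
The claim follows from Proposition~\ref{p:local}(1).

Hence the characteristic polynomials of the $\theta_\alpha$ glue to a tuple $b$ on $X$, and every $E_\alpha$ is a bundle over $B=B_b$. By Lemma~\ref{l:local-form}, $\cV$ is locally on $X_\ket$ in the essential image of $S_B$. As $S_B$ is a fully faithful morphism of stacks, the local preimages glue to a $B$-bundle $E$ with $S_B(E)\cong\cV$.
\end{proof}

\section{Comparison of cohomology}
For a $\Sym T$-module $M$ we write $\Dol(M)=(M\otimes\Omega^\bullet,\theta)$. The last assertion of Theorem~\ref{t:main} follows from the next result by taking global sections.

\begin{Theorem}\label{t:cohomology}
There is a natural isomorphism $R\nu_*S(E,\theta)\cong\Dol(E)$ in the derived category of $X_\ket$.
\end{Theorem}

We shall see that both sides depend only on the completion of $E$ along the zero section of the cotangent bundle. For nilpotent Higgs fields we can then use the standard Poincar\'e lemma for the Higgs--Tate algebra, as in \cite{Fal,AGT}. Since the truncations of $E$ need not be locally free, we begin with a flatness statement, cf.\ \cite[\S2]{Heu25} for $D=\emptyset$.

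\begin{Lemma}\label{l:flat}
Let $V=\Spa(R)$ be a chart and $M$ a finite $R$-module. Then $M\otimes^L_R\wh\O=M\otimes_R\wh\O$ on $V_\proket$.
\end{Lemma}
\begin{proof}
Choose a complex $P_\bullet$ of finite free $R^\circ$-modules such that $P_\bullet[1/p]$ resolves $M$. Call a $p$-torsionfree $R^\circ$-algebra $A$ \emph{good} if each $H_i(P_\bullet\otimes A)$ with $i>0$, and the $p$-power torsion of $H_0(P_\bullet\otimes A)$, is killed by a power of $p$. This property is preserved by almost flat $p$-torsionfree base change and by $p$-adic completion.

Let $V'=\Spa(R')$ be a refinement. Then $R'$ is flat over $R$, complexes of finite $R'$-modules have strict differentials, and $R'_\infty$ is a completed direct sum of copies of $R'$. Hence $\wh\O^+(V'_\infty)$ is good. By \cite[Lemma 5.3.8]{DLLZ}, the pro-finite-\'etale objects $W\to V'_\infty$ form a basis of $V_\proket$. By almost purity, $\wh\O^+(W)$ is the completion of an almost flat $\wh\O^+(V'_\infty)$-algebra, so it is good. The lemma follows by inverting $p$.
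\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cohomology}]
Let $I\subseteq\Sym T$ be the ideal generated by $T$. Since $\theta$ commutes with $\mathbf e$, the algebra $\Sym T$ acts on $\cV:=S(E,\theta)$. Put $E_n=E/I^nE$ and $\cV_n=\cV/I^n\cV$. We first show that the maps
\begin{equation}\label{eq:limits}
\Dol(E)\to R\varprojlim\Dol(E_n),\qquad R\nu_*\cV\to R\varprojlim R\nu_*\cV_n
\end{equation}
are isomorphisms. It suffices to do so after applying $R\Gamma(V,-)$, for charts $V$ on which $\cV\cong\LS_V(E,\theta)$ as in Lemma~\ref{l:local-form}.

Let $M=E(V)$. As $R$ is regular, $M/I^nM$ has a finite resolution by finite projective modules. So Lemma~\ref{l:flat} and Proposition~\ref{p:facts}(4) give
\[R\Gamma(V,\cV_n)=R\Gamma_\cts(\Gamma,M/I^nM\otimes_RR_\infty).\]
By Lemma~\ref{l:Koszul} and Proposition~\ref{p:facts}(2), both maps in \eqref{eq:limits} therefore become
\[\Kos(\theta;M)\to R\varprojlim\Kos(\theta;M/I^nM).\]
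The source is a complex of finite modules over the noetherian ring $R[\partial_1,\dots,\partial_d]$, and its cohomology is killed by $I$. By Artin--Rees, the functor $N\mapsto(N/I^nN)_n$ from finite modules to pro-modules is exact. So the map is an isomorphism.

Next we describe $\cV_n$. Let $B$ be a coherent quotient of $\Sym T$ acting on $E$, and let $B_n=B/I^nB$. The image of $T$ in $B_n$ is nilpotent, so it lies in $p^2B_n^{\circ\circ}$, and $\ol\tau=0$ for $B_n$. By Lemma~\ref{l:log} and Corollary~\ref{c:functorial}, the sheaves $\cA$ and $\cF$ for $B_n$ are canonically $\wh T\times g_*\mu_{p^\infty}$ and $\cT\times g_*\mu_{p^\infty}$. The action induced by $\mathbf e$ on $\wh E_n$ factors through $(u,\zeta)\mapsto\zeta\exp(\theta(u))$, as one sees on generators. Here the exponential is a finite sum. Thus, compatibly in $n$,
\[\cV_n=\cT\times^{\wh T}\wh E_n.\]

Let $\mathcal C$ be the $\wh\O$-algebra of polynomial functions on the affine bundle $\cT$, with its derivative $\mathrm d:\mathcal C\to\mathcal C\otimes\Omega$. Let $N$ be any coherent sheaf with a nilpotent Higgs field. Sections of $\cT\times^{\wh T}\wh N$ are functions $\varphi:\cT\to\wh N$ with $\varphi(\sigma+u)=\exp(-\theta(u))\varphi(\sigma)$. These are the polynomial solutions of $(\mathrm d+\theta)\varphi=0$. We get natural maps of complexes
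\[\cT\times^{\wh T}\wh N\longrightarrow\big(\wh N\otimes\mathcal C\otimes\Omega^\bullet,\ \mathrm d+\theta\big)\longleftarrow\Dol(N),\]
the second being the inclusion of constant functions. Given a local section $\sigma$ of $\cT$, multiplication by the polynomial $\sigma+u\mapsto\exp(\theta(u))$ turns $\mathrm d+\theta$ into $\mathrm d$. So the first map is a quasi-isomorphism by the polynomial Poincar\'e lemma, and we obtain
\[\kappa_N:\Dol(N)\to R\nu_*(\cT\times^{\wh T}\wh N).\]

We claim that $\kappa_N$ is an isomorphism. By Lemma~\ref{l:flat}, both sides take short exact sequences to triangles. Filtering $N$ by the $I^jN$ and taking finite resolutions locally, we reduce to $N=\O$ and $\theta=0$. In this case the two maps above are maps of differential graded algebras, so $\kappa_\O$ is multiplicative on cohomology sheaves. In degree one, a form $\omega$ has the primitive $\varphi(\sigma+u)=\omega(u)$, and $\gamma\varphi-\varphi=-\omega(c(\gamma))$ by \eqref{eq:sigma}. So up to sign, $\kappa_\O$ induces the isomorphism of Corollary~\ref{c:HT}. This proves the claim.

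The theorem follows by combining \eqref{eq:limits} with the limit of the $\kappa_{E_n}$.
\end{proof}

\section{Representations of the fundamental group}
Finite Kummer \'etale covers of $X$ are equivalent to finite \'etale covers of $U$ by \cite[Proposition 4.2.1]{DLLZ}. Fix a base point in $U(K)$, and let $\wt X=\varprojlim X'\in X_\proket$ be the limit of the connected pointed covers. It is a torsor under $\pi:=\pi_1^\et(U)$. A continuous representation $\rho:\pi\to\GL_n(K)$ defines a vector bundle $\cV_\rho$, by descent of $K^n\otimes\wh\O$ along the diagonal action.

The following is the logarithmic analogue of a result of Heuer \cite{Heu22,Heu24}, with the same proof.

\begin{Lemma}\label{l:universal}
We have $\wh\O(\wt X)=K$, and $H^1(\wt X,F)=0$ for $F=\mu_N$, $\wh\O$ and $1+\m\wh\O^+$. The functor $\rho\mapsto\cV_\rho$ is an equivalence onto the vector bundles which are trivial on $\wt X$.
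\end{Lemma}
\begin{proof}
The case of $\mu_N$ follows from Proposition~\ref{p:facts}(3). Each $X'$ is proper and log smooth, so $H^q(X'_\ket,\F_p)\otimes\O_K/p\to H^q(X'_\ket,\O^+/p)$ is an almost isomorphism by \cite[Theorem 6.2.1]{DLLZ}. In the colimit, and by induction on $k$, we find that $H^0(\wt X,\O^+/p^k)$ is almost $\O_K/p^k$ and that $H^1(\wt X,\O^+/p^k)$ is almost zero. Taking the limit over $k$ and inverting $p$ gives the statements on $\wh\O$. The case of $1+\m\wh\O^+$ follows from the logarithm sequence
\[0\to\mu_{p^\infty}\to1+\m\wh\O^+\to\wh\O\to0.\]
Finally, since $\wh\O(\wt X)=K$, a descent datum on a trivial bundle on $\wt X$ is the same as a continuous representation of $\pi$.
\end{proof}

\subsection{Residues and local monodromy}
Let $y\in X(K)$, with the induced log structure, and let $\wt y\to y$ be its universal pro-Kummer-\'etale cover. Its Galois group is the inertia group $I_y$. It has one generator $t_i$ for each $D_i$ containing $y$. Evaluating on $\wt y$, a vector bundle $\cV$ on $X_\proket$ has a fibre $\cV_y$, which is a continuous $K$-linear representation of $I_y$. The fibre of $\cV_\rho$ is the restriction of $\rho$ to $I_y$.

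For a vector bundle $E$ on $X_\ket$, the element $t_i$ acts on $E_y$ by an automorphism $t_{i,E}$ of finite order. If $z_i$ is a coordinate defining $D_i$, the residue $\Res_{i,y}\theta$ of a Higgs field is the endomorphism $\theta(\partial_i)$ of $E_y$.

\begin{Proposition}\label{p:monodromy}
There is an isomorphism $S(E,\theta)_y\cong E_y$ under which each $t_i$ acts as
\[t_{i,E}\cdot\Exp(\Res_{i,y}\theta).\]
\end{Proposition}
\begin{proof}
Let $B$ be a spectral algebra acting on $E$. We pull back the construction of \S\ref{s:twist} to $y$ and evaluate all sheaves on $\wt y$. Then $B$ becomes a finite $K$-algebra $B_y$, and both $C_{B_y}$ and $\ol B_y$ become the group of maps from $\operatorname{Spec}B_y$ to $K/p^2\m$. Let $\lambda:\operatorname{Spec}B_y\to K$ be the function defined by $\tau(\partial_i)$.

By \eqref{eq:sigma}, $t_i$ acts on $\cT_y$ as translation by $\partial_i$. It thus acts on the pullback of $\cQ_B$ as translation by $\lambda$, and on that of $\cP_B$ as multiplication by $\Exp(\lambda)$. So any $f\in\cF_y$ satisfies
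\[t_if=f\cdot(\partial_i,\Exp(\lambda)).\]
The element $w=\Exp(\tau(\partial_i))\in B_y$, defined by Jordan decomposition, has logarithm $\tau(\partial_i)$ and image $\Exp(\lambda)$ in $\ol G_{B_y}$. By Lemma~\ref{l:action}(1), $(\partial_i,\Exp(\lambda))$ acts on $E_y$ as $w$, that is, as $\Exp(\Res_{i,y}\theta)$. The isomorphism defined by $f$ is therefore as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:reps}]
The functor is $\rho\mapsto S^{-1}(\cV_\rho)$. It is fully faithful by Lemma~\ref{l:universal}, and (1) is Proposition~\ref{p:monodromy}. For (2), purity and the primitive comparison theorem \cite[Theorems 4.6.1 and 6.2.1]{DLLZ} give, in the limit over the $\mathbb L/p^k$, an isomorphism
\[H^q_\et(U,\mathbb L)\otimes_{\Z_p}K=H^q(X_\proket,\cV_\rho).\]
It remains to apply Theorem~\ref{t:cohomology}.
\end{proof}

\subsection{The essential image in rank one}
We use the following result of Heuer \cite[Theorem 1.1 and \S3]{Heu24}: A line bundle $M$ on $X$ becomes trivial on the universal pro-finite-\'etale cover of $X$ if and only if it is topologically torsion. If the Picard functor of $X$ is representable, this means that $M^{n!}\to1$. If $X$ is projective over $\C_p$, it means that $c_1(M)=0$ in $\mathrm{NS}(X)\otimes\Q$.

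Note that by \eqref{eq:stalk} for $Z=X$, the sheaf $R^1\varepsilon_*\O^\times$ is torsion. As $X$ is quasi-compact, every line bundle on $X_\ket$ does have a power which comes from $X$.

\begin{proof}[Proof of Theorem~\ref{t:rank-one}]
A Higgs line bundle is a pair $(L,\theta)$ with $\theta\in H^0(X,\Omega)$, and
\[S(L,\theta)=\wh L\otimes S(\O,\theta).\]
The second factor is computed with $B=\O$, for which $\mathbf e$ takes values in $1+\m\wh\O^+$. It is therefore trivial on $\wt X$ by Lemma~\ref{l:universal}. So for the first assertion we need to see that $\wh L$ is trivial on $\wt X$ if and only if $L$ is topologically torsion.

Suppose that $L^N$ is a topologically torsion line bundle on $X$. By Heuer's result, $\wh L^N$ is trivial on $\wt X$. The $N$-th roots of a trivialisation form a $\mu_N$-torsor on $\wt X$, which has a section by Lemma~\ref{l:universal}. Hence $\wh L$ is trivial on $\wt X$.

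Conversely, suppose that $\wh L\cong\cV_\chi$ for a character $\chi$. Choose $N$ such that $M=L^N$ comes from $X$. Then every inertia group $I_y$ acts trivially on the fibre of $\wh M\cong\cV_{\chi^N}$. So the finite covers defined by $\chi^N$ are \'etale at all $K$-points, hence \'etale, and $\chi^N$ factors through $\pi_1^\et(X)$. Thus $\wh M$ is trivial on the universal pro-finite-\'etale cover of $X$, viewed in $X_\proket$. The stalk computation in the proof of Proposition~\ref{p:constant} gives $\varepsilon_*(\O^+/p^k)=\O^+/p^k$, so the direct image of $\wh\O$ on $X_\proet$ is the usual completed structure sheaf. Hence $M$ is also trivial on this cover in $X_\proet$, and it is topologically torsion by Heuer's result.

This proves the first assertion, and the description over $\C_p$ follows from the one for $M$. Finally, $S$ and its inverse are exact, and extensions of trivial bundles on $\wt X$ are trivial because $H^1(\wt X,\wh\O)=0$. So the successive extensions of the Higgs line bundles just described correspond precisely to the successive extensions of characters.
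\end{proof}

\end{document}
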